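\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}

\title[Meromorphic functions and fundamental groups]{Meromorphic functions and
fundamental groups of compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the strong rigidity theorem of Siu, the fibration theorems of
Siu--Beauville and Carlson--Toledo, and Gromov's exclusion of fundamental groups
with infinitely many ends hold for all compact complex manifolds of algebraic
codimension at most two, with no assumption on metrics. For the statements about
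fundamental groups the bound is sharp. It follows that there are closed
parallelizable six-manifolds on which no complex structure has a non-constant
meromorphic function.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Very little is known about the topology of compact complex manifolds of dimension
at least three once the K\"ahler condition is dropped. In dimension two there are
strong restrictions, and even a parallelizable four-manifold need not be
complex~\cite{Yau76}. In dimension three every finitely presentable group is a
fundamental group, by a theorem of Taubes~\cite{Tau}. Problem~52 of Yau's
list~\cite{Yau93} proposes that from this dimension on every closed almost complex
manifold has a complex structure.

The same lack of obstructions affects the uniqueness of complex structures. The
model result is the strong rigidity theorem of Siu~\cite{Siu1,Siu2}:
\begin{thm}\label{t:Siu}
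Let $N$ be a compact quotient of an irreducible bounded symmetric domain of
dimension $n\geq 2$ by a torsion-free lattice. A map of non-zero degree from a
compact K\"ahler $n$-fold to $N$ is homotopic to a holomorphic or antiholomorphic
one. In particular, a compact K\"ahler manifold homotopy equivalent to $N$ is
biholomorphic to $N$ or to its conjugate.
\end{thm}
It is an open problem whether the last assertion is true for all compact complex
manifolds. Jost and Yau~\cite{JY} proved it for astheno-K\"ahler manifolds, a class
which contains all surfaces. Other theorems about harmonic maps were extended to
non-K\"ahler surfaces by Carlson and Toledo~\cite{CT2}, and to
pluri-K\"ahler--Weyl manifolds by Kokarev~\cite{Kok} and by Kokarev and
Kotschick~\cite{KK}. In dimension at least three, each of these results assumes a
special Hermitian metric.

Here we assume instead that there are enough meromorphic functions. The algebraic
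dimension $a(X)$ of a compact complex $n$-fold $X$ is the transcendence degree of
its field of meromorphic functions, and we call $n-a(X)$ the algebraic codimension.
For threefolds, algebraic codimension at most two means only that there is one
non-constant meromorphic function. This holds for the recently constructed complex
structures on the six-sphere that fiber over the projective line,
see~\cite{Eng,Via}, and one may ask whether all almost complex six-manifolds carry
complex structures of this kind.

We settle both the existence and the uniqueness problem within the class of
manifolds of algebraic codimension at most two: Yau's problem has a negative answer
in this class, and strong rigidity holds. We do not settle either problem for
complex structures with fewer meromorphic functions.

These conclusions come from restrictions on fundamental groups, which are proved in
Section~\ref{s:main}. Theorem~\ref{t:dense} says that Zariski dense representations
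in semisimple groups without compact factors come from the algebraic reduction.
Theorem~\ref{t:hyp} contains the Siu--Beauville and Carlson--Toledo theorems, and
Theorem~\ref{t:ends} excludes groups with infinitely many ends, as
Gromov~\cite{Gro89} did for K\"ahler manifolds. The proofs use harmonic maps only
on the base and on the fibers of the algebraic reduction. The base is projective.
The fibers have dimension at most two, and in that dimension the Siu--Sampson
argument works for every Hermitian metric, as in~\cite{JY,CT2,KK}.

Section~\ref{s:symm} contains the applications to existence and rigidity of complex
structures. In Section~\ref{s:appl} we show that algebraic codimension three is
allowed in Theorem~\ref{t:hyp} if there is a pluriclosed metric, and we discuss the
simplicial volume. Without further assumptions all three theorems fail in algebraic
codimension three, see Section~\ref{s:post}.

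For twistor spaces, relations between the algebraic dimension and the fundamental
group were found earlier by Campana~\cite{Cam} and Fujiki~\cite{Fuj}, using the
twistor lines. Our description of the fibers of the algebraic reduction goes back
to Ueno~\cite{Uen} and Kuhlmann~\cite{Kuh}.

\section{Preliminaries and background}\label{s:pre}

Manifolds are connected, and hyperbolic means of constant curvature $-1$.

\subsection{The algebraic reduction}\label{ss:red}

Let $X$ be a compact complex $n$-fold. There are a modification
$\mu\colon X'\to X$ with $X'$ smooth, a projective manifold $B$ of dimension
$a(X)$, and a holomorphic surjection
$$
r\colon X'\longrightarrow B
$$
with connected fibers, such that every meromorphic function on $X'$ is pulled back
from $B$; see~\cite[\S 3]{Uen}. This is the algebraic reduction. We identify
$\pi_1(X')$ with $\pi_1(X)$ by means of $\mu$. The algebraic dimension does not
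change under finite coverings.

Choose a divisor $\Delta\subset B$ such that $r$ is a submersion over
$B^\circ=B\setminus\Delta$, and put $X^\circ=r^{-1}(B^\circ)$. By modifying $B$ and
$X'$ over $\Delta$ we can arrange, when needed, that $\Delta$ has simple normal
crossings. A property holds for the general fiber if it holds over the complement
of a proper analytic subset of $B^\circ$. By Baire's theorem, countably many such
properties hold simultaneously for some fiber.

For a fiber $F$ over $B^\circ$ we have the exact sequence
$$
\pi_1(F)\longrightarrow\pi_1(X^\circ)\longrightarrow\pi_1(B^\circ)\longrightarrow 1 \ ,
$$
and $\pi_1(X^\circ)$ surjects onto $\pi_1(X)$. So the image $K$ of $\pi_1(F)$ in
$\pi_1(X)$ is a finitely generated normal subgroup, independent of $F$. We call it
the fiber group. A homomorphism $\rho\colon\pi_1(X)\to\Gamma$ that is trivial on
$K$ induces a homomorphism $\rho^\circ\colon\pi_1(B^\circ)\to\Gamma$ with the same
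image. The following is standard.

\begin{lem}\label{l:mer}
If $\rho$ is trivial on $K$, then $\rho^\circ$ sends the meridian of each component
of $\Delta$ to an element of finite order. If moreover the image of $\rho$ is
torsion-free, then $\rho$ factors through the surjection
$r_*\colon\pi_1(X)\to\pi_1(B)$.
\end{lem}
\begin{proof}
Let $D$ be a component of $\Delta$, and $E$ a component of the divisor $r^{-1}(D)$
that maps onto $D$. Take a small disk transverse to $E$ at a general point. Its
boundary is null-homotopic in $X'$, and projects to a conjugate of a positive power
of the meridian of $D$. This proves the first claim. The second follows because the
meridians normally generate the kernel of $\pi_1(B^\circ)\to\pi_1(B)$.
\end{proof}

The next lemma is a version for vector bundles of~\cite[Theorem~12.1]{Uen}.

\begin{lem}\label{l:sec}
Let $\E$ be a coherent sheaf on $X'$ which is locally free on $X^\circ$. For the
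general fiber $F$, linearly independent sections of $\E|_F$ have linearly
independent values at the general point of $F$.
\end{lem}
\begin{proof}
By Grauert's theorems $r_*\E$ is coherent, and its fiber at a general point $b$ is
the space of sections of $\E$ on $r^{-1}(b)$. Tensoring $\E$ with the pullback of
an ample line bundle, we may assume that $r_*\E$ is generated by global sections.
Then there are sections $s_1,\ldots,s_m$ of $\E$ on $X'$ which restrict to a basis
of $H^0(F,\E|_F)$ for general $F$.

Let $k$ be the generic rank of the subsheaf they generate, and number them so that
$s_1,\ldots,s_k$ are generically independent. Suppose that $k<m$. The kernel of
the map $\OO^{k+1}\to\E$ given by $s_1,\ldots,s_{k+1}$ is torsion-free of rank one,
and its non-zero local sections have non-zero last entry. The quotients of the
other entries by the last one do not depend on the local section chosen. They
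therefore define meromorphic functions on all of $X'$, and we obtain a relation
$$
s_{k+1}=\varphi_1s_1+\cdots+\varphi_ks_k
$$
on $X^\circ$ with $\varphi_i$ meromorphic on $X'$. The $\varphi_i$ come from $B$,
so they are constant on the general fiber. This contradicts the choice of the
$s_i$. Hence $s_1\wedge\cdots\wedge s_m$ does not vanish identically on $X^\circ$,
and so it does not vanish identically on the general fiber.
\end{proof}

Recall that a surface is of class VII if it is non-K\"ahler and has Kodaira
dimension $-\infty$.

\begin{prop}\label{p:fiber}
The general fiber of $r$ has no non-constant holomorphic map to a closed Riemann
surface of genus $\geq 2$. If $a(X)\geq n-2$, then some fiber $F$ over $B^\circ$
either has virtually solvable fundamental group or is a surface of class VII.
\end{prop}
\begin{proof}
A map as in the first statement would give two linearly independent holomorphic
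one-forms that are pointwise proportional. This is excluded by Lemma~\ref{l:sec}
with $\E=\Omega^1_{X'/B}$.

Applying the lemma also to all powers of the canonical bundle of $X'$, we find a
fiber $F$ which in addition has all its plurigenera at most one. If $F$ is a point
or a curve, then $\pi_1(F)$ is abelian. If $F$ is a surface not of class VII, then
by the Enriques--Kodaira classification~\cite[Chapter VI]{BHPV} its minimal model
is rational, ruled over an elliptic curve, a torus, or a K3, Enriques, bielliptic
or Kodaira surface. All of these have virtually nilpotent fundamental groups.
\end{proof}

To return from $X'$ to $X$ we use a familiar extension property.

\begin{lem}\label{l:ext}
Let $N$ be a compact complex manifold covered by a bounded symmetric domain. Every
meromorphic map from a complex manifold to $N$ is holomorphic.
\end{lem}
\begin{proof}
The indeterminacy set has codimension at least two, so its complement in a small
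ball is simply connected. On this complement the map lifts to the domain, which we
realize as a bounded convex set. The lift extends over the ball by Riemann's
theorem, and it takes values in the open domain by the maximum principle.
\end{proof}

\subsection{Hermitian harmonic maps}\label{ss:harm}

Let $(F,\omega)$ be a compact Hermitian manifold of dimension $d\geq 2$, and let
$u$ be an equivariant map from its universal covering to a symmetric space of
non-compact type. With $d^c=i(\bar\partial-\partial)$, put
$$
\beta=d_\nabla d^cu \ , \qquad \eta=\langle du\wedge d^cu\rangle \ .
$$
Both are of type $(1,1)$. The form $\eta$ descends to $F$, is semipositive, and
vanishes exactly where $du$ does. The map $u$ is called Hermitian harmonic if
$\beta\wedge\omega^{d-1}=0$, and pluriharmonic if $\beta=0$. Since
$d\eta=-\langle du\wedge\beta\rangle$, the form $\eta$ is closed when $u$ is
pluriharmonic.

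The Siu--Sampson formula~\cite{Siu1,Sam} expresses $dd^c\eta$ as the sum of a
multiple of $\langle\beta\wedge\beta\rangle$ and a curvature term; it does not
involve $\omega$. If $u$ is Hermitian harmonic, the products of these two terms
with $\omega^{d-2}$ have the same sign at every point. Now suppose that $\omega$ is
astheno-K\"ahler, that is,
\begin{equation}\label{eq:ast}
dd^c\omega^{d-2}=0 \ .
\end{equation}
As observed by Jost and Yau~\cite{JY}, Stokes's theorem then forces both terms to
vanish, and so $u$ is pluriharmonic. Condition~\eqref{eq:ast} is empty for $d=2$.

The following theorem is due to Carlson and Toledo~\cite{CT1} in the K\"ahler case.
For surfaces see~\cite{CT2} and~\cite[Theorem~3.4]{KK}. We recall the argument to
make clear that only~\eqref{eq:ast} is needed.

\begin{thm}\label{t:CT}
Let $F$ be a compact complex manifold which has dimension at most two or is
astheno-K\"ahler, and let $N$ be a closed hyperbolic manifold. Every homomorphism
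$\pi_1(F)\to\pi_1(N)$ with non-cyclic image factors through the homomorphism
induced by a holomorphic map of $F$ onto a closed Riemann surface of genus
$\geq 2$.
\end{thm}
\begin{proof}
Abelian subgroups of $\pi_1(N)$ are cyclic, so the image is non-abelian. This
settles the case $d\leq 1$, and gives the bound on the genus in general.

For $d\geq 2$, a map inducing the homomorphism is not homotopic into a closed
geodesic. By the existence theorem of~\cite{JY} it is homotopic to a Hermitian
harmonic map $u$. This map is pluriharmonic, hence real analytic. For a hyperbolic
target the vanishing of the curvature term says that $du(T^{1,0}F)$ has dimension
at most one, so that $u$ has real rank at most two~\cite{Sam}. If the maximal rank
were one, then an open set would be mapped into a geodesic. By analyticity the lift
of $u$ would map the whole universal covering into a geodesic, and the image of the
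homomorphism would be cyclic. Thus the rank is two on an open dense set. A
pluriharmonic map with these properties, defined on any closed complex manifold,
factors through a holomorphic map to a closed Riemann surface; see~\cite{Kok}
and~\cite[Theorem~2.6]{KK}.
\end{proof}

\subsection{Surfaces of class VII}\label{ss:VII}

We shall not assume any classification of these surfaces. What we need is the
following result of Chiose--Toma~\cite{ChT} and Brunella~\cite{Bru}.

\begin{thm}\label{t:rank}
A non-K\"ahler compact complex surface with a smooth closed semipositive
$(1,1)$-form that is not identically zero is elliptic, or is a possibly blown-up
Hopf or Inoue surface.
\end{thm}

Elliptic surfaces of class VII are themselves possibly blown-up Hopf
surfaces~\cite[V.18]{BHPV}. So a surface of class VII with such a form has
virtually solvable fundamental group.

\begin{prop}\label{p:VII}
Let $F$ be a surface of class VII whose fundamental group is not virtually
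solvable. Then
\begin{enumerate}
\item every irreducible representation $\pi_1(F)\to SL_m(\C)$ preserves a positive
definite Hermitian form, and
\item no quotient of $\pi_1(F)$ has infinitely many ends.
\end{enumerate}
\end{prop}
\begin{proof}
In each case we assume the contrary and produce a form as in
Theorem~\ref{t:rank}. Fix a Hermitian metric with $dd^c\omega=0$, which exists by
Gauduchon's theorem~\cite{Gau}.

For (1) we use the theorem of L\"ubke~\cite{Lub} that a stable flat bundle on a
compact Hermitian manifold has an Einstein metric. Irreducible flat bundles are
stable. A metric on the bundle is an equivariant map to $GL_m(\C)/U(m)$, and the
Einstein condition says that the $\omega$-trace of $\beta$ is a constant multiple
of the identity. As the determinant bundle is trivial, the maximum principle shows
that this constant is zero and that the determinant of the metric is constant. We
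obtain an equivariant Hermitian harmonic map $u$ to $SL_m(\C)/SU(m)$. It is
pluriharmonic since $d=2$, and it is non-constant since there is no invariant
positive form. Thus $\eta$ is closed, semipositive and not identically zero.

For (2), let $\hat F\to F$ be a Galois covering whose group $Q$ has infinitely many
ends. Define an elliptic operator $P$ on functions by
$(Pv)\,\omega^2=-dd^cv\wedge\omega$. For real $v$ with compact support in $\hat F$,
the condition $dd^c\omega=0$ gives
$$
\int v\,Pv\;\omega^2=\int dv\wedge d^cv\wedge\omega \ ,
$$
and the right-hand side is a fixed positive multiple of $\|dv\|_{L^2}^2$. As $Q$ is
not amenable, $\|dv\|_{L^2}\geq c\,\|v\|_{L^2}$ for some $c>0$, by~\cite{Bro}. The
Lax--Milgram lemma shows that $P\colon W^{1,2}\to W^{-1,2}$ is invertible.

Choose a smooth function $\chi$ on $\hat F$ such that $d\chi$ has compact support
and both $\chi^{-1}(0)$ and $\chi^{-1}(1)$ have infinite volume. Solve $Pv=P\chi$
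with $v\in W^{1,2}$, and put $h=\chi-v$. Then $Ph=0$, and $h$ is not constant
because $v\in L^2$. The local elliptic estimates are uniform on $\hat F$, so $dh$
and all its derivatives are square integrable. The $(1,1)$-form $dd^ch$ is
primitive, hence anti-self-dual. By Stokes's theorem for integrable forms on a
complete manifold,
$$
\|dd^ch\|_{L^2}^2=-\int dd^ch\wedge dd^ch=-\int d\,(d^ch\wedge dd^ch)=0 \ .
$$
Therefore the semipositive form $dh\wedge d^ch$ is closed. By the Sobolev
inequalities, the series $\sum_{q\in Q}q^*(dh\wedge d^ch)$ converges with all
derivatives on compact sets. Its sum descends to the required form on $F$.
\end{proof}

\section{Restrictions on fundamental groups}\label{s:main}

We keep the notation of Subsection~\ref{ss:red}. Our first result reduces the
study of a large class of representations to the projective case. The Zariski
topology used is the real one given by the adjoint representation.

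\begin{thm}\label{t:dense}
Let $X$ be a compact complex $n$-fold with $a(X)\geq n-2$, and $G$ a connected
semisimple Lie group with trivial center and no compact factors. Every
representation $\rho\colon\pi_1(X)\to G$ with Zariski dense image is trivial on the
fiber group of the algebraic reduction. If the image is torsion-free, then $\rho$
factors through $r_*\colon\pi_1(X)\to\pi_1(B)$.
\end{thm}
\begin{proof}
Suppose that $\rho(K)$ is non-trivial. Then it has non-trivial projection $H$ to
some simple factor $G_0$ of $G$. The Zariski closure of $H$ is normalized by a
Zariski dense subgroup of $G_0$, hence by $G_0$. It is not finite, because $G_0$ is
connected with trivial center. As the Lie algebra $\mathfrak g_0$ is simple, $H$ is
Zariski dense in $G_0$. In particular $H$ is not virtually solvable.

Let $F$ be a fiber as in Proposition~\ref{p:fiber}. Since $\pi_1(F)$ surjects onto
$H$, it is not virtually solvable, and $F$ is a surface of class VII. Let $V$ be an
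irreducible summand of the representation of $G_0$ on $\mathfrak g_0\otimes\C$.
The action on $V$ has determinant one. By Zariski density, a complex subspace of
$V$ or a Hermitian form on $V$ that is invariant under $H$ is invariant under
$G_0$. Hence $\pi_1(F)$ acts irreducibly on $V$. It preserves no positive definite
form, since a non-compact simple group has no non-trivial finite-dimensional
unitary representation. This contradicts Proposition~\ref{p:VII}(1).

So $\rho(K)$ is trivial, and the last assertion follows from Lemma~\ref{l:mer}.
\end{proof}

\begin{cor}\label{c:proj}
If a torsion-free Zariski dense subgroup of $G$ is the fundamental group of a
compact complex manifold of algebraic codimension at most two, then it is the
fundamental group of a projective manifold.
\end{cor}
\begin{proof}
The inclusion in $G$ factors through the surjection $r_*$, which is therefore an
isomorphism.
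\end{proof}

For hyperbolic targets no density is needed, and the argument does not use the
classification of surfaces.

\begin{thm}\label{t:hyp}
Let $X$ be a compact complex $n$-fold. Assume that $a(X)\geq n-2$, or that the
general fiber of $r$ is astheno-K\"ahler. Let $N$ be a closed hyperbolic manifold
and $\rho\colon\pi_1(X)\to\pi_1(N)$ a homomorphism with non-cyclic image. Then
there is a holomorphic map $p$ with connected fibers from $X$ onto a closed Riemann
surface of genus $\geq 2$ such that $\rho$ factors through $p_*$.
\end{thm}
\begin{proof}
If $\rho(K)$ were not cyclic, then by Theorem~\ref{t:CT} the general fiber would
map onto a curve of genus $\geq 2$, contrary to Proposition~\ref{p:fiber}. If
$\rho(K)$ were infinite cyclic, then the image of $\rho$ would preserve its axis in
hyperbolic space. Acting freely and properly on a line, the image would be cyclic.
So $\rho(K)$ is trivial, and $\rho$ factors through $\pi_1(B)$ by
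Lemma~\ref{l:mer}.

Now apply Theorem~\ref{t:CT} to the projective manifold $B$. After Stein
factorization we obtain a map $B\to C$ with connected fibers onto a curve of genus
$\geq 2$, through which $\rho$ factors. The resulting meromorphic map from $X$ to
$C$ is holomorphic by Lemma~\ref{l:ext}. Its fibers are the images under $\mu$ of
the connected fibers of $X'\to C$.
\end{proof}

Since surface groups contain and surject onto non-abelian free groups, we obtain
the Siu--Beauville theorem, for which we refer to~\cite[Chapter~2]{ABCKT} in the
K\"ahler case.

\begin{cor}\label{c:SB}
A manifold $X$ as in Theorem~\ref{t:hyp} fibers holomorphically over a closed
Riemann surface of genus $\geq 2$ if and only if $\pi_1(X)$ has a non-abelian free
quotient.
\end{cor}

The next theorem applies also to groups that have no useful linear representations.

\begin{thm}\label{t:ends}
The fundamental group of a compact complex $n$-fold $X$ with $a(X)\geq n-2$ has at
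most two ends. In particular, it is not a free product of two non-trivial groups,
unless both have order two.
\end{thm}
\begin{proof}
Suppose that $\Gamma=\pi_1(X)$ has infinitely many ends. A finitely generated group
with an infinite finitely generated normal subgroup of infinite index has one end.
So $K$ is finite or has finite index. In the second case $K$ has infinitely many
ends, and is not virtually solvable. As $K$ is a quotient of $\pi_1(F)$, this
contradicts Propositions~\ref{p:fiber} and~\ref{p:VII}(2). Thus $K$ is finite, and
$Q=\Gamma/K$ has infinitely many ends.

We may assume that $\Delta=\sum D_i$ has simple normal crossings. By
Lemma~\ref{l:mer}, the meridian of $D_i$ has finite order $m_i$ under the
surjection $\pi_1(B^\circ)\to Q$. Kawamata's covering
theorem~\cite[Theorem~17]{Kaw} provides a projective manifold $Y$ and a finite
surjection $Y\to B$ whose ramification indices over $D_i$ are divisible by $m_i$.
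The pullback of our homomorphism then extends to $\pi_1(Y)\to Q$, with image of
finite index. The corresponding connected covering $\hat Y$ has infinitely many
ends. Napier and Ramachandran~\cite{NR} proved that a complete K\"ahler manifold of
bounded geometry with at least three ends has a proper holomorphic map onto a
Riemann surface. Let $\hat Y\to S$ be such a map; the surface $S$ is not compact.

Let $Z$ be the normalization of the component of $X'\times_BY$ that dominates
$X'$. It is finite over $X'$, and surjects onto $Y$. The two homomorphisms
$\pi_1(Z)\to Q$ coming from $X'$ and from $Y$ agree on the part of $Z$ over
$B^\circ$. Since $Z$ is normal, the fundamental group of this part surjects onto
$\pi_1(Z)$, so they agree. Let $\hat Z$ and $\hat X$ be the connected coverings of
$Z$ and $X'$ defined by the kernels of the maps to $Q$. We have a finite surjection
$\hat Z\to\hat X$ and a proper surjection $\hat Z\to\hat Y\to S$.

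The second map shows that $\hat Z$ is holomorphically convex, with Remmert
reduction of dimension one. Taking symmetric functions along the fibers of the
first map, we see that $\hat X$ is holomorphically convex. Its reduction has
dimension one, because $\hat X$ is non-compact and its holomorphic functions pull
back to $\hat Z$. The same holds for the universal covering of $X'$, which is
finite over $\hat X$. The reduction $R$ of this universal covering is normal, so it
is an open Riemann surface. It is simply connected, since the reduction map is
proper with connected fibers. Thus $R$ is homeomorphic to a plane. The group
$\Gamma$ acts properly and cocompactly on $R$, and so has one end. This is a
contradiction.
\end{proof}

\begin{rem}
Two ends do occur, as Hopf manifolds of algebraic codimension one show. The same
examples show that the image in Theorem~\ref{t:hyp} must be assumed non-cyclic.
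\end{rem}

\section{Locally symmetric spaces}\label{s:symm}

We now turn to the two problems from the Introduction. Recall that $X$ is called
Moishezon if $a(X)=n$. Carlson and Toledo~\cite{CT1} showed that if a compact
K\"ahler manifold maps with non-zero degree to a closed locally symmetric space of
non-compact type, then the target is locally Hermitian symmetric.

\begin{thm}\label{t:dom}
Let $X$ be a compact complex $n$-fold with $a(X)\geq n-2$. Suppose that $X$ has a
map $f$ of non-zero degree to a closed oriented locally symmetric space $N$ of
non-compact type. Then $X$ is Moishezon, and $N$ is locally Hermitian symmetric.
\end{thm}
\begin{proof}
Passing to finite coverings of $X$ and $N$, we may assume that $\pi_1(N)$ lies in
the identity component $G$ of the isometry group of the universal covering. The
image of $f_*$ has finite index in $\pi_1(N)$. It is therefore a torsion-free
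lattice in $G$, and is Zariski dense by Borel's density theorem. By
Theorem~\ref{t:dense}, $f_*$ factors through $r_*$. As $N$ is aspherical,
$f\circ\mu$ is homotopic to $g\circ r$ for some map $g\colon B\to N$. The degree of
$f\circ\mu$ is not zero, so $B$ has dimension $n$ and $g$ has non-zero degree. The
theorem of Carlson and Toledo applies to $g$.
\end{proof}

This gives strong rigidity without a metric hypothesis.

\begin{thm}\label{t:rigid}
Let $N$ be as in Theorem~\ref{t:Siu}, and let $X$ be a compact complex $n$-fold
with $a(X)\geq n-2$. Every homotopy equivalence $f\colon X\to N$ is homotopic to a
biholomorphism onto $N$ or onto its conjugate.
\end{thm}
\begin{proof}
By Theorem~\ref{t:dom} the manifold $X$ is Moishezon, so it has a modification
$\nu\colon X''\to X$ with $X''$ a projective manifold. By Theorem~\ref{t:Siu},
after conjugating $N$ if necessary, $f\circ\nu$ is homotopic to a holomorphic map.
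By Lemma~\ref{l:ext} this descends to a holomorphic map $h\colon X\to N$. It is
homotopic to $f$, because $\nu$ is an isomorphism on fundamental groups and $N$ is
aspherical. So $h$ has degree one, and is a modification.

Suppose that the Jacobian of $h$ vanishes along an irreducible divisor $E$. By
Zariski's main theorem $h(E)$ has codimension at least two, so that $h_*[E]=0$.
Since $h$ is a homotopy equivalence, $E$ is null-homologous. But then $\nu^*E$ is a
non-zero effective divisor with zero cohomology class on a projective manifold,
which is impossible. Hence $h$ is a covering of degree one.
\end{proof}

In particular, a complex threefold that is homotopy equivalent to a compact ball
quotient, and is not itself a ball quotient, has only constant meromorphic
functions. For real hyperbolic manifolds Theorem~\ref{t:dom} is an obstruction to
existence.

\begin{cor}\label{c:Yau}
For every $n\geq 3$ there is a closed parallelizable $2n$-manifold on which every
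complex structure has algebraic dimension at most $n-3$. There are closed almost
complex six-manifolds, both parallelizable ones and aspherical ones, on which no
complex structure has a non-constant meromorphic function.
\end{cor}
\begin{proof}
Every closed hyperbolic manifold has a stably parallelizable finite
covering~\cite{Sul}. Let $N$ be such a covering in dimension $2n$. Its Euler number
is even, since its Stiefel--Whitney classes vanish. By connected sums with copies
of $S^1\times S^{2n-1}$ or of $S^2\times S^{2n-2}$ we obtain a stably
parallelizable manifold $M$ with Euler number zero. Such a manifold of even
dimension is parallelizable~\cite{BK}. It maps with degree $\pm1$ to $N$, and $N$
is not locally Hermitian symmetric. By Theorem~\ref{t:dom}, no complex structure on
$M$ has algebraic codimension at most two.

For $n=3$ the same argument applies to $N$ itself. This manifold is aspherical, and
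is almost complex because it is spin~\cite{Wall}.
\end{proof}

\begin{ex}
There are simpler examples if one does not ask for a map to a hyperbolic manifold.
The connected sum
$(S^1\times S^5)\#(S^1\times S^5)\#(S^2\times S^4)$ is parallelizable, and its
fundamental group is free of rank two. By Theorem~\ref{t:ends}, any complex
structure on it has algebraic dimension zero. Both this obstruction and the one in
Corollary~\ref{c:Yau} persist under connected sum with an arbitrary closed oriented
manifold.
\end{ex}

\section{Further applications}\label{s:appl}

\subsection{Pluriclosed metrics}

A Hermitian metric is pluriclosed if $dd^c\omega=0$. This agrees
with~\eqref{eq:ast} in dimension three, but in higher dimensions it does not allow
one to integrate the Siu--Sampson formula. It does pass to submanifolds, and so we
gain one dimension in the fibers.

\begin{thm}\label{t:SKT}
Let $X$ be a compact pluriclosed $n$-fold with $a(X)\geq n-3$. Then the conclusions
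of Theorem~\ref{t:hyp} and Corollary~\ref{c:SB} hold for $X$. The group $\pi_1(X)$
is neither a non-abelian free group nor the fundamental group of a closed
hyperbolic manifold of dimension $\geq 3$.
\end{thm}
\begin{proof}
By Hironaka's theorem we can obtain $X'$ from $X$ by blowing up along smooth
centers. The existence of a pluriclosed metric is preserved by such
blowups~\cite{FT}. The smooth fibers of $r$ are then pluriclosed of dimension at
most three, and Theorem~\ref{t:hyp} applies.

If $\pi_1(X)$ is non-cyclic and embeds in the fundamental group of a closed
hyperbolic manifold, the embedding factors through the surjection $p_*$. So
$\pi_1(X)$ is the fundamental group of a closed Riemann surface. The groups in the
statement have cohomological dimension different from two.
\end{proof}

This covers all pluriclosed fourfolds with a non-constant meromorphic function.

\subsection{Simplicial volume}

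If the fiber group is amenable, the first conclusion of Theorem~\ref{t:dom} holds
for all targets of positive simplicial volume.

\begin{prop}\label{p:vol}
Let $X$ be a compact complex $n$-fold with non-zero simplicial volume and
$a(X)\geq n-2$. Then either $X$ is Moishezon, or a smooth fiber of its algebraic
reduction is a surface of class VII with non-amenable fundamental group.
\end{prop}
\begin{proof}
Suppose that neither alternative holds. Then $\dim B<n$, and $\pi_1(F)$ is amenable
by Proposition~\ref{p:fiber}. Take $\Delta$ with normal crossings, and let
$W\subset B$ be a polydisk in which $\Delta$ is a union of coordinate hyperplanes.
The fundamental group of $r^{-1}(W\setminus\Delta)$ is an extension of a free
abelian group by a quotient of $\pi_1(F)$. It is amenable, and so is its quotient
$\pi_1(r^{-1}(W))$.

Refine a covering of $B$ by such polydisks to one of multiplicity at most
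$2\dim B+1\leq 2n$, and pull it back to $X'$. We obtain an open covering of
multiplicity at most $2n$ by sets whose fundamental groups have amenable images in
$\pi_1(X')$. By Gromov's vanishing theorem~\cite[3.1]{Gro82}, the simplicial volume
of $X'$ is zero. Since $\mu$ has degree one, so is that of $X$.
\end{proof}

The global spherical shell conjecture would exclude the second alternative.

\section{Postscript}\label{s:post}

The bound on the algebraic codimension in Section~\ref{s:main} cannot be improved.

\begin{ex}
By~\cite{Tau} there is a compact complex threefold $Z$ whose fundamental group is
free of rank two. For $n\geq 3$ put $X=Z\times\C P^{n-3}$. Then $a(X)\geq n-3$, and
$\pi_1(X)$ has infinitely many ends, so that $a(X)=n-3$ by Theorem~\ref{t:ends}. An
embedding of $\pi_1(X)$ in a cocompact torsion-free Fuchsian group has Zariski
dense image. It does not factor through a surjection onto the fundamental group of
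a projective manifold, because such a surjection would be an isomorphism, and a
free group of rank two has a subgroup of index two with odd first Betti number.
Thus the conclusions of Theorems~\ref{t:dense}, \ref{t:hyp} and~\ref{t:ends} all
fail for $X$.
\end{ex}

Replacing $Z$ by the other threefolds of Taubes, we see that three is the least
integer $d$ such that all finitely presentable groups are fundamental groups of
compact complex manifolds of algebraic codimension at most $d$.

We do not know whether the bound is also sharp in Theorem~\ref{t:rigid}. Our
arguments say nothing about threefolds of algebraic dimension zero. In particular,
they do not decide whether the six-manifolds in Corollary~\ref{c:Yau} have any
complex structure at all.

\end{document}
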